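\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\size}[1]{[\![#1]\!]}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Id}{Id}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\title[Density of blowup and loss of uniqueness]{Density of Finite Time Blowup and Loss of Uniqueness for the Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the critical threshold problem for the incompressible Euler equations in $\R^n$. The restricted Euler model breaks down generically in 3D, but has an open set of globally regular configurations in 4D. We prove that the full equations have no open set of globally regular data in any dimension $n\ge3$: smooth data which blow up in finite time are \emph{dense} in $H^\infty(\R^n)$. Indeed, any smooth solution which lives beyond time $T$ can be made to blow up at time $T$ by an initial perturbation of the optimal size $O(1/T)$. After the blowup, the perturbed flow has infinitely many continuations which conserve energy. Thus, admissible weak solutions need not be unique even for $C^\infty$ initial data.
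\end{abstract}

\maketitle

\section{Euler equations and critical thresholds}

Our subject is the competition between global regularity and finite time breakdown in the unforced Euler equations
\begin{equation}\label{euler}
\partial_tu+u\cdot\nabla u=-\nabla p,\qquad \dv u=0,\qquad x\in\R^n,\quad n\ge3 .
\end{equation}
The initial data are taken from the Fr\'echet space $H^\infty_\sigma$ of divergence-free fields in $\bigcap_mH^m(\R^n)$. Each $u_0\in H^\infty_\sigma$ launches a unique smooth solution on a maximal interval $[0,T^*(u_0))$. We call $u_0$ \emph{sub-critical} if $T^*(u_0)=\infty$, and \emph{super-critical} otherwise.

Along particle paths, the velocity gradient $M=\nabla u$ obeys the Riccati equation
\[
M'+M^2=-H,\qquad H:=\nabla^2p .
\]
The trace of $H$ is the local quantity $-\tr M^2$, while the rest of $H$ is nonlocal. The \emph{restricted Euler} model \cite{Vi} keeps only the isotropic part of $H$, and so closes the dynamics of the eigenvalues of $M$. In 3D its breakdown is generic \cite{Vi,LT}. In 4D, however, Liu, Tadmor and Wei \cite{LTW} found a \emph{critical threshold}: an open set of initial spectra gives rise to global solutions.

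Much less is known about the full equations. Blowup has been established for $C^{1,\alpha}$ velocities, in \cite{El} for $n=3$ and in \cite{SWZZ} for all $n\ge3$, and for smooth velocities in the presence of a boundary \cite{CH}. Very recently, following the program of C\'ordoba and Mart\'inez-Zoroa \cite{CM}, smooth super-critical data were constructed in $\R^3$ by OpenAI \cite{OA} (see also \cite{Zh}) and in $\mathbb T^3$ by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. These are particular odd solutions. In the axisymmetric class, \cite{Ax} produces blowup from any swirl-free datum by adding a swirl which is small in $L^\infty$. None of these results excludes an open set of sub-critical data.

Two questions arise. Do the full equations admit a critical threshold, say in 4D? And does the initial datum determine the flow once a singularity has formed? Concerning the latter, recall that a weak solution is \emph{admissible} if its energy does not exceed the initial energy. Such a solution agrees with the smooth one as long as the latter exists \cite{BDS}. Non-uniqueness of admissible solutions is known for various classes of non-smooth data, consult \cite{DS1,Sz,SW,DRS,CZZ}. For smooth data it is known in compressible flow, after shock formation \cite{CKMS}.

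We answer both questions in the negative. We begin with the scaling of the problem.

\begin{lem}\label{lem:scale}
For $r>0$ one has $T^*(ru_0)=T^*(u_0)/r$. If $m\ge n$, then $T^*(u_0)\ge c/\|u_0\|_{H^m}$ with $c=c(n,m)>0$.
\end{lem}

Indeed, $ru(rt,x)$ solves \eqref{euler} together with $u$, and the lower bound is the classical local theory \cite{KP}. Hence a perturbation of the rest state which blows up by time $T$ has size at least $c/T$. Our first result says that a perturbation of this order suffices, whatever the underlying flow.

\begin{thm}\label{thm:dense}
Let $n\ge3$ and $m\ge0$. There is a constant $C=C(n,m)$ such that for every $u_0\in H^\infty_\sigma$ and every $0<T<T^*(u_0)$ there exists $\tilde u_0\in H^\infty_\sigma$ with
\[
\|\tilde u_0-u_0\|_{H^m}\le \frac CT,\qquad T^*(\tilde u_0)=T .
\]
In particular, the super-critical data are dense in $H^\infty_\sigma$.
\end{thm}

No symmetry or smallness is required of $u_0$. The sub-critical set therefore has empty interior, in 4D just as in 3D. It follows that a generic solution either blows up or outgrows any prescribed rate.

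\begin{cor}
Let $\Psi$ be a positive continuous function on $[0,\infty)$. The sub-critical data for which $\sup_{t\ge0}\|\curl u(t)\|_{L^\infty}/\Psi(t)<\infty$ form a meagre subset of $H^\infty_\sigma$.
\end{cor}

To see this, consider the sub-critical data for which the supremum is at most a given integer. This set is closed, by continuous dependence and the Beale--Kato--Majda criterion \cite{BKM,KP}. By Theorem \ref{thm:dense} it has empty interior.

Our second result concerns the flow after the breakdown.

\begin{thm}\label{thm:wild}
The datum $\tilde u_0$ in Theorem \ref{thm:dense} can be chosen so that, for some $\delta>0$, equations \eqref{euler} have infinitely many weak solutions on $[0,T+\delta)$ with initial value $\tilde u_0$ and
\[
\|u(t)\|_{L^2}=\|\tilde u_0\|_{L^2}\quad\text{for a.e. }t\in[0,T+\delta).
\]
There are also infinitely many which are smooth on $[0,T)$ and satisfy $\|u(t)\|_{L^2}<\|\tilde u_0\|_{L^2}$ for a.e. $t\in(T,T+\delta)$.
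\end{thm}

Thus every sub-critical datum is a limit, in $H^\infty_\sigma$, of smooth data with infinitely many admissible solutions. We do not claim that the blowup is stable. The proof of density uses the room available at spatial infinity, a device familiar from ill-posedness theory \cite{BL}, and does not cover periodic flows.

The blowup mechanism is that of \cite{OA,ABC}. Each wave in a cascade is amplified by the shear of its predecessor. An asymmetric wave profile keeps the pressure Hessian bounded from above, and this bound makes a two-point problem in time coercive, as in \cite{Br}. We add two ingredients. The first is a nonlinear shadowing lemma with polynomial losses, which corrects an arbitrary small error to an exact solution. It allows the cascade to be run in any dimension, without symmetry, and to be restarted in the presence of another flow. The second is a way to extract energy from the cascade after the singular time, from the smallest scales upward. Apart from the classical theory of smooth solutions, the only result on \eqref{euler} which we use without proof is the subsolution criterion of De Lellis and Sz\'ekelyhidi.

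The shadowing lemma is proved in \S2. In \S3 we analyze the amplitude of a wave in a strong shear, and in \S4 we turn this wave into an exact solution with a stronger shear. Theorem \ref{thm:dense} is proved in \S5 and Theorem \ref{thm:wild} in \S6. A smoothing argument is left to the appendix.

\section{Lagrangian dynamics}

The singular time will be $t=0$. Fix $\tau\in(0,1]$ and let $I=[-\tau,t^+]$ with $0\le t^+\le\tau$. Unless stated otherwise, constants $C$ depend only on $n$ and $\tau$. Primes denote time derivatives, $\PP$ is the Leray projection, and $\QQ=\Id-\PP$.

Let $\|\cdot\|_m$ be the norm of $\mathcal X_m=C^2(I;H^m)$. We consider maps $X(t,\alpha)=\alpha+\zeta(t,\alpha)$ with $\zeta\in\bigcap_m\mathcal X_m$, and write
\[
F=\nabla X,\qquad J=\det F,\qquad M=F'F^{-1},\qquad H=-F''F^{-1}.
\]
With $\kappa:=2n$, the \emph{size} of $X$ is
\[
\size X:=\inf\{A\ge2:\ \|\zeta\|_m\le A^{\kappa^m}\text{ for all }m\ge0\}.
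\]
This definition rests on the following fact, proved by induction. If $A\ge2$, $x_{-1}=0$ and $x_m\ge0$, then
\begin{equation}\label{rec}
x_m\le A^{C\kappa^m}(1+x_{m-1})^n\ \ \forall m\ge0\quad\Longrightarrow\quad 1+x_m\le A^{2(C+1)\kappa^m}\ \ \forall m\ge0 .
\end{equation}
Bounds of the form $A^{C\kappa^m}$ on derivatives of order $m$ are preserved, with a new $C$ independent of $m$, under products and differentiation. By \eqref{rec}, the same holds for reciprocals of functions bounded below by $A^{-C}$.

We write the Euler equations as $\Phi(X)=0$, where
\[
\Phi(X):=\Big(\PP[F^\top X''],\ \QQ\int_0^1\adj(\Id+s\nabla\zeta)\,\zeta\,ds\Big).
\]
By the Piola identity, the divergence of the second component is $J-1$. The curl of the first component involves only first spatial derivatives of $\zeta$ and $\zeta''$. Hence no derivative is lost: for $m\ge n$, $\Phi$ is a bounded polynomial map of degree $n$ from $\mathcal X_m$ to
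\[
\mathcal Y_m:=C(I;\PP H^m)\times C^2(I;\QQ H^m).
\]
If $\Phi(X)=0$ we call $X$ \emph{exact}. In that case $X(t)$ is a proper local diffeomorphism with $J=1$, hence a volume preserving diffeomorphism. The field $u=X'\circ X^{-1}$ is an $H^\infty$ solution of \eqref{euler}, with $M=\nabla u\circ X$ and $H=\nabla^2p\circ X$. Conversely, flow maps of $H^\infty$ solutions are exact.

Discarding the gradient $\nabla(\xi\cdot X'')$, we find
\[
D\Phi(X)\xi=\big(\PP[F^\top\xi''-F''^\top\xi],\ \QQ[\adj(F)\xi]\big).
\]
We call $X$ \emph{coercive} if $|J-1|+|J'|\le\frac1{10}$ and $H\le\tau^{-2}$, the latter in the sense of quadratic forms. For such $X$ put $E=F/J=\adj(F)^{-1}$. Finally, let
\[
\mathcal Z_m:=\{z\in\mathcal X_m:\ \PP z=0\text{ at both endpoints of }I\}.
\]

\begin{lem}\label{lem:lin}
If $X$ is coercive, then $\mathcal Lz:=D\Phi(X)(Ez)$ is an isomorphism $\mathcal Z_m\to\mathcal Y_m$ for each $m\ge0$. The norm of its inverse is at most $(2+\|\zeta\|_{m+n})^{C_m}$, and also at most $\size X^{C\kappa^m}$.
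\end{lem}

\begin{proof}
The second component of $\mathcal Lz$ is $\QQ z$, so it remains to find $z_1=\PP z$. The bilinear form of this problem, on $H^1_0(I;\PP L^2)$, is
\[
\mathfrak a(z_1,z_2)=\iint(Ez_1)'\cdot(Fz_2)'+Ez_1\cdot F''z_2 .
\]
Put $\xi=Ez_1$. The Poincar\'e constant of $I$ is at most $2\tau/\pi$, so
\[
\mathfrak a(z_1,z_1)=\iint J|\xi'|^2+J'\xi\cdot\xi'-J\xi\cdot H\xi\ \ge\ \Big(0.9-\frac{0.2}\pi-\frac{4.4}{\pi^2}\Big)\iint|\xi'|^2 .
\]
The constant exceeds $1/3$. The Lax--Milgram lemma gives a unique $z_1$, with a bound polynomial in $\|\zeta\|_n$. The coefficient of $z_1''$ in the equation is $\PP J^{-1}F^\top F\PP$, which is positive definite on $\PP L^2$ with a polynomially bounded inverse. Solving for $z_1''$ shows that $z_1$ is $H^2$, and then $C^2$, in time. This settles $m=0$.

The coefficients of $\mathcal L$ act by multiplication, and $\PP,\QQ$ commute with translations. Difference quotients therefore yield
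\[
\|z\|_m\le K_m\big(\|\mathcal Lz\|_{\mathcal Y_m}+\|z\|_{m-1}\big),
\]
where $K_m$ obeys bounds of both the stated forms. Induction and \eqref{rec} conclude the proof.
\end{proof}

\begin{lem}[Shadowing]\label{lem:shadow}
For $m_0\ge n$ there is $C_0=C_0(n,\tau,m_0)$ with the following property. Let $X$ be coercive and of finite size, let $A\ge2+\|\zeta\|_{m_0+n}$, and assume $\|\Phi(X)\|_{\mathcal Y_{m_0}}\le A^{-C_0}$. Then there is an exact $\tilde X$ such that
\[
\|\tilde X-X\|_{m_0}\le A^{C_0}\|\Phi(X)\|_{\mathcal Y_{m_0}},\qquad\size{\tilde X}\le\size X^{C_0}.
\]
\end{lem}

\begin{proof}
Here constants may depend on $m_0$. The polynomial map $G(z)=\Phi(X+Ez)$ from $\mathcal Z_{m_0}$ to $\mathcal Y_{m_0}$ has $DG(0)=\mathcal L$, and $\|D^2G\|\le A^C$ on the unit ball. For large $C_0$, the map $z\mapsto z-\mathcal L^{-1}G(z)$ is thus a contraction of the ball of radius $2\|\mathcal L^{-1}\|\|\Phi(X)\|$. Its fixed point satisfies $G(z)=0$ and $\|DG(z)^{-1}\|\le2\|\mathcal L^{-1}\|$. Set $\tilde X=X+Ez$.

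For higher regularity we use translations, as in \cite{EM}. The translates of $(\zeta,E)$ depend smoothly on the shift in $\mathcal X_{m_0}\times C^2(I;W^{m_0,\infty})$. The translates of $z$ depend continuously on the shift and solve the translated equation. By the implicit function theorem they depend smoothly on it, so $z\in\mathcal Z_m$ for all $m$.

Now apply a spatial derivative $\partial$ of order $m-m_0\ge1$ to $G(z)=0$. This expresses $DG(z)\partial z$ as a polynomial of degree at most $n$ in lower derivatives of $z$, whence
\[
\|z\|_m\le\size X^{C\kappa^m}(1+\|z\|_{m-1})^n .
\]
The bound on $\size{\tilde X}$ follows from \eqref{rec}.
\end{proof}

Applying the lemma to Fourier truncations of $\zeta$, we obtain

\begin{cor}\label{cor:reg}
Let $m_0\ge n$. An exact map with $H\le\frac12\tau^{-2}$ is a limit, in $\mathcal X_{m_0}$, of exact maps of finite size.
\end{cor}

\section{Amplitude dynamics}

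The wave vector $k$ and the velocity amplitude $v$ of a short wave solve the system \cite{CC}
\begin{equation}\label{cc}
k'=-M^\top k,\qquad v'=-Mv+\mu k,\qquad\mu:=\frac{2\,k\cdot Mv}{|k|^2},
\end{equation}
which conserves $k\cdot v$. Let $L$ be a large parameter, and set
\[
h=\exp(L^{3/4}),\qquad\Lambda=\exp(L^{2/3}),\qquad\eta=h^{-1/4}.
\]
We write $a\otimes b=ab^\top$. A continuous matrix function $M(t)$, $|t|\le h^{-1/3}$, is an \emph{$L$-shear} if there are a constant matrix $B$, orthonormal vectors $e_1,e_2,e_3$, and $C^1$ vectors $\nu(t)\perp q(t)$ with $\nu(0)=e_1$, $q(0)=e_2$, such that
\begin{gather}
|B|\le\Lambda,\qquad b:=e_1\cdot Be_2\ge\Lambda^{-1},\qquad0\le e_3\cdot Be_2\le bL^{-8},\label{sh1}\\
|M-B-h\,q\otimes\nu|+|\nu'+B^\top e_1|+|q'+Be_2-2be_1|\le\eta .\label{sh2}
\end{gather}
The shear is \emph{strict} if \eqref{sh2} holds with $\eta/2$. Put $\lambda=\sqrt{2hb}$ and $t_0=-L^{21}/\lambda$. For large $L$ we have $-h^{-1/3}<t_0$ and $h^{-2/3}<1/\lambda<h^{-1/3}$.

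\begin{lem}\label{lem:ode}
Let $M$ be an $L$-shear, with $L$ large. There are vectors $k_0\perp v_0$ of length at most $2$, and a positive increasing function $w$ on $[t_0,1/\lambda]$ with
\[
w(0)=1,\qquad w\le5,\qquad w(t_0+1/\lambda)\le e^{-L^3},
\]
such that the solution of \eqref{cc} with value $(k_0,v_0)$ at $t_0$ has the following properties on this interval.

\{i\} The propagator of the $v$-equation on $\R^n$, from $t_1$ to $t\ge t_1$, has norm at most $h\,w(t)/w(t_1)$.

\{ii\} $k\cdot Mv>0$, $\ \frac12\le|k|\le h$, and $|v(0)|\ge1/(h\,w(t_0))$.

\{iii\} At $t=0$, let $e_1^+=k/|k|$ and $e_2^+=v/|v|$. There is a unit vector $e_3^+$ orthogonal to both such that
\[
b^+:=e_1^+\cdot Me_2^+\ge b/4,\qquad0\le e_3^+\cdot Me_2^+\le b^+L^{-16}.
\]
Properties \{i\} and \{ii\} persist, with the same $w$, when $M,k_0,v_0$ are perturbed by at most $h^{-2}$.
\end{lem}

\begin{proof}
We write $O_*(r)$ for a quantity bounded by $\Lambda^Cr$, and note that $O_*(\eta)\to0$ as $L\to\infty$. Put $\gamma=L^{-4}$ and $\beta=e_3\cdot Be_2/b\in[0,\gamma^2]$. Dots denote derivatives in $s=\lambda(t-t_0)\in[0,s_*+1]$, where $s_*=L^{21}$. On this interval
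\[
\nu=e_1+O_*(\eta^2),\qquad q=e_2+O_*(\eta^2),\qquad\tilde B:=M-hq\otimes\nu=B+O_*(\eta).
\]
We shall use twice the following consequence of Duhamel's formula. Suppose a linear system on $[0,s_*+1]$ has a propagator of norm $O_*(1)g(s)/g(s_1)$ for some $g>0$. Then a change of its coefficients by $O_*(\eta)$ changes the propagator by $O_*(\eta)g(s)/g(s_1)$.

Introduce the rescaled components
\[
\vartheta=-\frac h\lambda\,k\cdot q,\qquad x=-\frac h\lambda\,\nu\cdot v .
\]
Choose $k_0=e_3+c_2e_2$ and $v_0=e_2+c_1e_1+c_3e_3$ so that $\vartheta=\gamma$, $x=1$ and $k\cdot v=0$ at $s=0$. Then $c_i=O_*(\eta^2)$. The perturbations allowed in the lemma are absorbed in the error terms below.

\emph{The wave vector.} Since $\nu\cdot q=0$, \eqref{cc} and \eqref{sh2} give
\[
\dot k=\vartheta e_1,\qquad\dot\vartheta=(b^{-1}Be_2-e_1)\cdot k,
\]
up to $O_*(\eta)$ in the coefficients. The vector $b^{-1}Be_2-e_1$ is orthogonal to $e_1$, so this system is nilpotent and its propagator is $O_*(1)$. Therefore
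\[
k=e_3+\varphi e_1+O_*(\eta),\qquad\vartheta=\dot\varphi+O_*(\eta),\qquad\varphi:=\gamma s+\tfrac12\beta s^2 .
\]
Let $D=1+\varphi^2$. We record that $\dot\varphi^2=\gamma^2+2\beta\varphi\le2\gamma^2D$.

\emph{The amplitude.} We have the exact identities
\begin{equation}\label{Mv}
Mv=\tilde Bv-\lambda xq,\qquad k\cdot Mv=k\cdot\tilde Bv+2b\,x\vartheta .
\end{equation}
Insert them in \eqref{cc} and in $\dot x=-(\nu\cdot v)'/2b$. Up to $O_*(\eta)$ in the coefficients, the pair $(v,x)$ solves
\begin{equation}\label{lim}
\dot v=xe_2,\qquad(Dx)^{\displaystyle\cdot}=b^{-1}(e_1-\varphi e_3)\cdot Bv .
\end{equation}
For $v=ye_2$ this becomes $(D\dot y)^{\displaystyle\cdot}=(1-\beta\varphi)y$, a variant of the reduced equation of \cite{OA,ABC}. The substitution $d\rho=D^{-1/2}ds$, $W=D^{1/4}y$ turns it into
\[
W_{\rho\rho}=UW,\qquad U=1+\frac{\gamma^2}4+\frac{\dot\varphi^2}{4D}\in[1,2].
\]
Take the solution with $W=W_\rho=1$ at $s=0$, that is, $y=\dot y=1$. The ratio $\Gamma=W_\rho/W$ solves $\Gamma_\rho=U-\Gamma^2$, so $1\le\Gamma\le\sqrt2$. Since $D\le4$ for $s\le1/\gamma$, we get $W(s_*)\ge\exp(L^4/2)$. Hence $w:=W(s)/W(s_*)$ has the stated properties.

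The first order system for $(W,W_\rho)$ has nonnegative coefficients. By comparison with our positive solution, its propagator is bounded by $CW(s)/W(s_1)$. In \eqref{lim} the part of $v$ orthogonal to $e_2$ is constant and acts as a source. So \eqref{lim}, and with it the exact system for $(v,x)$, has a propagator of norm $O_*(1)W(s)/W(s_1)$. As $|x|=O_*(h^{1/2})|v|$, this proves \{i\}. It also gives
\[
v=y\big(e_2+O_*(\eta)\big),\qquad x=y\big(r+O_*(\eta)\big),\qquad r:=\frac{\dot y}y=\frac\Gamma{\sqrt D}-\frac{\varphi\dot\varphi}{2D}.
\]
By \eqref{Mv}, $k\cdot Mv=by\,(\varphi+\beta+2\dot\varphi r+O_*(\eta))$, where
\[
\varphi+\beta+2\dot\varphi r=\varphi\Big(1-\frac{\dot\varphi^2}D\Big)+\beta+\frac{2\dot\varphi\Gamma}{\sqrt D}\ \ge\ \frac\varphi2+\frac{2\gamma}{\sqrt D}\ \ge\ \gamma .
\]
These formulas prove \{ii\}. They also give $b^+\ge b/4$, because $\varphi(s_*)\ge L^{17}$.

\emph{The new frame.} At $t=0$ we have $\nu=e_1$ and $q=e_2$. Choose $D_1$ and $c$ so that $\tilde e=\varphi k-D_1e_1+ce_2$ is orthogonal to $v$ and to $k$. These two conditions give
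\[
c=-\frac{\lambda}{h}\,\frac{D_1x}{e_2\cdot v},\qquad D_1=D+O_*(\eta).
\]
Consequently
\[
\tilde e=\varphi e_3-e_1+O_*(\eta),\qquad\tilde e\cdot e_2=-\frac\lambda h\big(\varphi\dot\varphi+Dr+O_*(\eta)\big).
\]
Using \eqref{Mv} once more,
\[
\frac{\tilde e\cdot Mv}{by}=\beta\varphi-1+2\varphi\dot\varphi r+2Dr^2+O_*(\eta)=2\Gamma^2-1-\frac{\gamma^2}2+\frac{\dot\varphi^2}{2D}+O_*(\eta).
\]
This lies in $[\frac12,4]$. With $e_3^+=\tilde e/|\tilde e|$ we conclude that $0\le e_3^+\cdot Me_2^+\le5b/\varphi\le20\,b^+L^{-17}$.
\end{proof}

\section{Wave dynamics: from one shear to the next}

An exact map $X$ on $[-\tau,h^{-1/3}]$ is said to have \emph{level $L$} if
\[
\size X\le e^L,\qquad H\le\tfrac34\tau^{-2},\qquad M(\cdot,0)\text{ is an $L$-shear}.
\]
We now pass from level $L$ to level $L^2$. Put
\[
h_+=\exp(L^{3/2}),\quad\eps=\exp(-L^{7/4}),\quad I_+=[-\tau,h^{-2/3}],\quad\mathcal B=\{|\alpha|\le1/h_+\}.
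\]
We write $g\lesssim r$, or $g=\cO(r)$, if $|g|\le\exp(CL^{8/5})\,r$. For large $L$ this factor exceeds any fixed power of $h_+$, and it is $\eps^{-o(1)}$.

Apply Lemma \ref{lem:ode} to $M(\cdot,0)$. For each $\alpha$ solve \eqref{cc} with
\[
k=F^{-\top}k_*,\qquad v(t_0,\alpha)=F(t_0,\alpha)v_*,
\]
where the constant vectors $k_*\perp v_*$ reproduce $k_0,v_0$ at $(t_0,0)$. Then $k\cdot v=0$. On $\mathcal B$, the matrix $M$ and the data vary by at most $e^{CL}/h_+\le h^{-2}$, so \{i\} and \{ii\} of the lemma hold there. We multiply $k_*$ and $v_*$ by constants so that $|k|=|v|=1$ at $(t,\alpha)=(0,0)$. After this normalization, $|v_*|\le e^{CL}w(t_0)$. By Duhamel's formula, $k$, $|k|^{-1}$, $v$ and their first derivatives are bounded by $e^{CL}$ on $[t_0,h^{-2/3}]\times\mathcal B$.

Fix a Gevrey function $0\le g\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Let $\chi(\alpha)=g(h_+|\alpha|)$. Let $f$ be the $2\pi$-periodic function of zero mean with
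\[
f'(\theta)=\frac{g(h_+^2\theta)-c}{1-c}\quad(|\theta|\le\pi),
\]
where $c$ is the mean of $g(h_+^2\theta)$. Thus $-h_+^{-2}\le f'\le1$, and $f'=1$ for $|\theta|\le\frac12h_+^{-2}$. Finally, let $\psi(t)$ be a fixed smooth step function, rescaled to rise from $0$ to $1$ on $[t_0,t_0+1/\lambda]$.

\begin{prop}\label{prop:step}
Let $m_0\ge n$ and $L\ge L_*(n,\tau,m_0)$. If $X$ has level $L$, there is an exact map $X_+$ on $I_+$, with velocity $u_+$, such that:

\{i\} $\size{X_+}\le\exp(L^{15/8})$, $\ H_+\le H+e^{-L}$, and $M_+(\cdot,0)$ is a strict $L^2$-shear.

\{ii\} $\|X_+-X\|_{m_0}\le\eps$ on $[-\tau,-h^{-1/3}]$, and $\|u_+-u\|_{L^2}\lesssim\eps$ on $I_+$.

\{iii\} For $0\le t\le h^{-2/3}$, at the point $x=X(t,\alpha)$ and with $\theta=k_*\cdot\alpha/\eps$,
\begin{equation}\label{eul}
u_+-u=\eps h_+\chi f(\theta)\,v+\cO(\eps^2),\qquad\nabla u_+-\nabla u=h_+\chi f'(\theta)\,v\otimes k+\cO(\eps).
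\end{equation}
\end{prop}

\begin{proof}
We construct an approximate solution by an expansion of order $N=N(n,\tau,m_0)$ in mean and oscillating profiles (cf. \cite{Ch,OA,ABC}), and then apply the shadowing lemma.

\emph{Step 1: profiles.} For a function $\phi(t,\alpha,\theta)$ which is $2\pi$-periodic in $\theta$, let $\av\phi$ be its mean and $\tilde\phi=\phi-\av\phi$. Call $\phi$ \emph{tame} if it is continuous in $t$ with values in each $H^m_{\alpha,\theta}$ and
\[
\|\phi(t)\|_{H^m_{\alpha,\theta}}\le h_+^{C_N\kappa^m}\quad\text{for all }m,
\]
with $C_N$ independent of $m$ and $L$. Call $\phi$ a \emph{wave} if $\av\phi=0$, if it is supported in $\{t\ge t_0,\ \alpha\in\mathcal B\}$, and if $\phi/w$ is tame. For displacements we require the same of two time derivatives.

Consider a product of profiles, each of which is the sum of a wave and a tame function of $(t,\alpha)$. The product is tame. Its oscillating part is a wave, since only terms containing a wave contribute to it and $w\le5$.

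Put $\mathcal Iv=F\int_{t_0}^tF^{-1}v$. Then
\begin{equation}\label{I}
(\mathcal Iv)'-M\mathcal Iv=v,\qquad(\mathcal Iv)''+H\mathcal Iv=v'+Mv,\qquad k\cdot\mathcal Iv=\int_{t_0}^tk\cdot v .
\end{equation}
Given a wave $\phi$, there is a wave $\xi\perp k$ such that $\xi''+H\xi-\phi$ is parallel to $k$. Indeed, add the component of $\phi$ orthogonal to $k$ as a source in the $v$-equation of \eqref{cc}, solve with zero data at $t_0$, and apply $\mathcal I$. The bounds follow by differentiating the equation in $(\alpha,\theta)$ and using Lemma \ref{lem:ode}\{i\}, the monotonicity of $w$, and \eqref{rec}. The same argument shows that
\[
\xi_1:=h_+\psi\chi f(\theta)\,\mathcal Iv
\]
is a wave, where $v$ is again the amplitude fixed above. By \eqref{I}, $\xi_1\perp k$ and
\begin{equation}\label{xi1}
\xi_1'-M\xi_1=h_+\psi\chi f\,v,\qquad\xi_1''+H\xi_1=h_+\psi\chi f\,\mu k,
\end{equation}
up to terms containing $\psi'$ or $\psi''$. Those terms are $e^{-L^3}$ times tame profiles. Since $e^{-L^3}$ is smaller than any fixed power of $\eps$, we call them negligible.

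\emph{Step 2: the expansion.} Let
\[
\xi=\sum_{i=1}^N\eps^i\xi_i,\qquad\pi=\sum_{i=1}^N\eps^{i+1}\pi_i,\qquad\nabla^\eps=\nabla+\eps^{-1}k_*\partial_\theta,
\]
and define
\[
\mathcal M=F^\top(\xi''+H\xi)+(\nabla^\eps\xi)^\top\xi''+\nabla^\eps\pi,\qquad
\mathcal V=\int_0^1\adj(F+s\nabla^\eps\xi)\,\xi\,ds .
\]
After the substitution $\theta=k_*\cdot\alpha/\eps$, the map $X^a=X+\xi$ satisfies $\Phi(X^a)=(\PP\mathcal M,\QQ\mathcal V)$. Moreover,
\[
\mathcal J:=\dv^\eps\mathcal V=\det(F+\nabla\xi)-1+\eps^{-1}k_*\cdot\adj(F+\nabla\xi)\,\partial_\theta\xi .
\]
Denote coefficients of $\eps^i$ by a subscript $i$. For $1\le i\le N$ we impose
\begin{equation}\label{hier}
\tilde{\mathcal J}_{i-1}=0,\qquad\tilde{\mathcal M}_i=0,\qquad\PP\av{\mathcal M_i}=0,\qquad\QQ\av{\mathcal V_i}=0 .
\end{equation}
With dots standing for terms which involve only profiles of index less than $i$,
\begin{gather*}
\mathcal J_{i-1}=k\cdot\partial_\theta\xi_i+\cdots,\\
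F^{-\top}\mathcal M_i=\xi_i''+H\xi_i+k\Big(\partial_\theta\pi_i+\sum_{l=1}^{i}\partial_\theta\xi_l\cdot\xi_{i+1-l}''\Big)+\cdots .
\end{gather*}
For $i=1$ we have $\mathcal J_0=0$ and $\mathcal V_1=F^{-1}\xi_1$. Since $\av f=\av{ff'}=0$, \eqref{xi1} shows that a wave $\pi_1$ can be chosen so that $\mathcal M_1$ is negligible. So \eqref{hier} holds for $i=1$ up to a negligible error.

For $i\ge2$ we solve in the following order. The first condition in \eqref{hier} determines $k\cdot\tilde\xi_i$. Step 1 then provides the part of $\tilde\xi_i$ orthogonal to $k$, so that $F^{-\top}\tilde{\mathcal M}_i$ is parallel to $k$. Neither operation involves $\av{\xi_i}$.

Next, the term $\partial_\theta\xi_1\cdot\av{\xi_i}''$ has zero mean. Also $\av{\adj(F+s\,\partial_\theta\xi_1\otimes k_*)}=F^{-1}$, because the adjugate is affine along rank one perturbations with a fixed right factor. The last two conditions in \eqref{hier} therefore prescribe $D\Phi(X)\av{\xi_i}$ in terms of known tame profiles. Lemma \ref{lem:lin} gives a tame solution $\av{\xi_i}$ on $I_+$. Finally, the wave $\pi_i$ is chosen to cancel $\tilde{\mathcal M}_i$.

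\emph{Step 3: the exact solution.} The field $\tilde{\mathcal V}$ is supported in $\mathcal B$ and has divergence $\sum_{i\ge N}\eps^i\tilde{\mathcal J}_i$. Since $n\ge3$, the $H^{m_0}$ norm of this divergence controls that of $\QQ\tilde{\mathcal V}$, and likewise for two time derivatives. All other terms left in $\Phi(X^a)$ are negligible or of order $\eps^{N+1}$. Each spatial derivative costs a factor $\eps^{-1}$, so for large $L$, depending on $N$,
\[
\|\Phi(X^a)\|_{\mathcal Y_{m_0}}\le\eps^{N-m_0-1},\qquad\size{X^a}\le\eps^{-2}.
\]
Uniformly, and together with two time derivatives,
\[
\nabla X^a=(\Id+\partial_\theta\xi_1\otimes k)F+\cO(\eps).
\]
The leading term has determinant $1$ and inverse $F^{-1}(\Id-\partial_\theta\xi_1\otimes k)$. By \eqref{xi1},
\begin{equation}\label{MH}
M^a=M+h_+\psi\chi f'\,v\otimes k+\cO(\eps),\qquad H^a=H-h_+\psi\chi f'\mu\,k\otimes k+\cO(\eps).
\end{equation}
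As $\mu>0$ and $f'\ge-h_+^{-2}$, we find $H^a\le H+e^{CL}/h_++\cO(\eps)$. Thus $X^a$ is coercive.

Apply Lemma \ref{lem:shadow} with $A=\eps^{-3\kappa^{m_0+n}}$. Neither $A$ nor $C_0$ depends on $N$, so we may fix $N$ with $A^{C_0}\eps^{N-m_0-1}\le\eps^2$. We obtain an exact $X_+$ with
\[
\|X_+-X^a\|_{m_0}\le\eps^2,\qquad\size{X_+}\le\eps^{-2C_0}\le\exp(L^{15/8}).
\]
In particular, \eqref{MH} holds for $M_+$ and $H_+$, and $H_+\le H+e^{-L}$.

\emph{Step 4: conclusion.} At $\alpha=0$ and for $|t|\le h_+^{-1/3}$ we have $\psi\chi f'=1$. Take $B=M(0,0)$, $\nu=k(\cdot,0)$ and $q=v(\cdot,0)$ in the definition of an $L^2$-shear. Then \eqref{sh1} follows from Lemma \ref{lem:ode}\{iii\} and $|B|\le e^{CL}$. By \eqref{cc} and \eqref{MH}, the left side of \eqref{sh2} is at most $e^{CL}h_+^{-1/3}+\cO(\eps)\le\frac12h_+^{-1/4}$. This proves \{i\}.

The waves vanish for $t\le t_0$, and $\av{\xi_1}=0$. This gives the first part of \{ii\}. The second part follows from
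\[
(u_+-u)\circ X_+=X_+'-X'-(u\circ X_+-u\circ X).
\]
The right side also equals $\eps(\xi_1'-M\xi_1)+\cO(\eps^2)$. Together with \eqref{xi1} and \eqref{MH}, this proves \eqref{eul} with the left sides evaluated at $X_+(t,\alpha)$. Finally,
\[
X^{-1}(X_+(\alpha))=\alpha+\eps F^{-1}\xi_1+\cO(\eps^2),\qquad k_*\cdot F^{-1}\xi_1=0 .
\]
Passing to the labels of $X$ thus changes both $\alpha$ and $\theta$ by $\cO(\eps)$, and \{iii\} follows.
\end{proof}

\section{No critical threshold: finite time blowup}

We first show that any solution of sufficiently high level can be completed to a singular one.

\begin{lem}\label{lem:iter}
Let $m_0\ge n$, and let $X_0$ have level $L_0$, with $H\le\frac12\tau^{-2}$ and $L_0$ large depending on $n,\tau,m_0$. Put
\[
L_j=L_0^{2^j},\qquad h_j=\exp(L_j^{3/4}),\qquad\eps_j=\exp(-L_j^{7/8}).
\]
Then Proposition \ref{prop:step} generates maps $X_j$ of level $L_j$ which converge, in every $\mathcal X_m$ on compact subintervals of $[-\tau,0)$, to an exact map $X_\infty$, and
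\begin{equation}\label{tail}
\|X_\infty-X_j\|_{m_0}\le2\eps_{j+1}\quad\text{on }[-\tau,-h_j^{-1/3}].
\end{equation}
The velocities $u_j$ converge to $u_\infty$ in $C([-\tau,0];L^2)$, and $\|\nabla u_\infty(t)\|_{L^\infty}$ is unbounded as $t\uparrow0$.
\end{lem}

\begin{proof}
Choose integers $m_j\ge m_0$ which tend to infinity so slowly that $L_j\ge L_*(n,\tau,m_j)$. Apply the proposition to $X_j$ with index $m_j$; the corresponding $\eps$ is $\eps_{j+1}$. The upper bound on $H$ increases in total by $\sum e^{-L_j}\le\frac18$, so the iteration never stops. Convergence and \eqref{tail} follow from part \{ii\} of the proposition. At $t=-h_j^{-1/3}$ and $\alpha=0$, \eqref{tail} gives $|M_\infty-M_j|\le e^{CL_j}\eps_{j+1}\le1$. Hence $|M_\infty|\ge h_j/2$ there, by \eqref{sh1} and \eqref{sh2}.
\end{proof}

\emph{A first singular solution.} Take $\tau=1$. By Lemma \ref{lem:scale} and Corollary \ref{cor:reg}, there is an exact map $X$ of finite size on $[-1,1]$ with $H\le\frac1{16}$ and $M(0,0)\ne0$. Being trace-free, $M(0,0)$ is not a multiple of the identity. Let $e_2^+$ be a unit vector which is not an eigenvector. Let $e_1^+$ be the direction of the component of $M(0,0)e_2^+$ orthogonal to $e_2^+$, and let $e_3^+$ be a unit vector orthogonal to both. Then
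\[
e_1^+\cdot M(0,0)e_2^+>0,\qquad e_3^+\cdot M(0,0)e_2^+=0 .
\]
Solve \eqref{cc} at $\alpha=0$ with $k(0)=e_1^+$ and $v(0)=e_2^+$. Replacing $X(t)$ by $X(ct)$ with a small $c>0$, we may assume $k\cdot Mv>0$ on $[-1,1]$.

Now run the construction of \S4 with $t_0=-1$ and $w=\psi\equiv1$. For large $L$, the propagator bound, the sign condition on $\mathcal B$, and the conditions on the new frame used in Step 4 all hold, because $X$ is fixed. These were the only uses of the shear in the proof of Proposition \ref{prop:step}\{i\}. We obtain maps of arbitrarily high level with $H\le\frac18$.

Apply Lemma \ref{lem:iter} to one of them, with $m_0=n$. We denote the resulting maps by $\id+\zeta_j$, $j\le\infty$, and the limit velocity on $[-1,0)$ by $V$. All these maps satisfy $H\le\frac14$. They are fixed from now on and depend only on $n$.

\begin{proof}[Proof of Theorem \ref{thm:dense}]
We may assume that $m\ge n$ is an integer. Put $m_0=m+1$. Let $u$ be the solution with datum $u_0$, and let $U(t)=Tu(T(1+t))$. Choose $\tau\le\frac12$ so small that $U$ is smooth on $[-1,\tau]$ and its pressure Hessian is at most $\frac18\tau^{-2}$. A superscript $y$ will denote translation by $y\in\R^n$.

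On $[-1,-\tau]$ the field $U^y+V$ is bounded in $H^{m+1}$, uniformly in $y$. It solves \eqref{euler} up to a force which tends to zero in $H^m$ as $|y|\to\infty$. The standard $H^m$ stability estimate, applied backward in time, therefore gives a $\delta>0$ with the following property for all large $|y|$:

\smallskip
\noindent(S) Every field in $H^\infty_\sigma$ within distance $\delta$ of $(U^y+V)(-\tau)$ in $H^m$ is the final value of a smooth solution on $[-1,-\tau]$. The initial value of this solution lies within distance $1$ of $(U^y+V)(-1)$ in $H^m$.
\smallskip

By Corollary \ref{cor:reg}, there is an exact map $\id+\bar\zeta$ of finite size on $[-\tau,\tau]$, with $H\le\frac14\tau^{-2}$, whose velocity $\bar U$ satisfies $\|(\bar U-U)(-\tau)\|_{H^m}\le\delta/2$. Consider the superposition
\[
X^{j,y}=\id+\zeta_j+\bar\zeta^{\,y}\qquad\text{on }[-\tau,h_j^{-1/3}].
\]
For large $j$ its size is at most $2\exp(L_j^{15/16})$, by Proposition \ref{prop:step}\{i\}.

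Fix such a $j$ and let $|y|\to\infty$. The mixed terms in the polynomial $\Phi$ vanish for displacements with disjoint supports. Approximating by compactly supported displacements, we conclude that $\Phi(X^{j,y})\to0$ in $\mathcal Y_{m_0}$. Likewise $J\to1$ and $J'\to0$ uniformly, $H\le\frac14\tau^{-2}+o(1)$, and $M(\cdot,0)$ converges uniformly to a strict $L_j$-shear. Lemma \ref{lem:shadow} provides an exact map at distance $o(1)$ from $X^{j,y}$ in $\mathcal X_{m_0}$. If $j$ is large, the size of this map is at most
\[
\big(2\exp(L_j^{15/16})\big)^{C_0}\le e^{L_j}.
\]
We may thus choose $y=y_j$, with $|y_j|\ge j$, so that this exact map has level $L_j$, satisfies $H\le\frac12\tau^{-2}$, and lies within $1/j$ of $X^{j,y}$.

Starting from it, Lemma \ref{lem:iter} produces a smooth solution on $[-\tau,0)$ which blows up at $t=0$. By \eqref{tail}, its displacement at $t=-\tau$ equals $\zeta_\infty+\bar\zeta^{\,y_j}+o(1)$ in $H^{m+1}$ as $j\to\infty$, and similarly for the time derivative. Its velocity at that time is therefore $(\bar U^{y_j}+V)(-\tau)+o(1)$ in $H^m$.

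Since $\delta$ does not depend on $j$, (S) applies for large $j$. The solution extends smoothly back to $t=-1$, where it lies within $1+\|V(-1)\|_{H^m}$ of $Tu_0^{y_j}$. Undoing the translation and the scaling proves the theorem, with $C=1+\|V(-1)\|_{H^m}$. Density follows because $T$ and $m$ are arbitrary when $u_0$ is sub-critical.
\end{proof}

\section{Beyond the breakdown: loss of uniqueness}

We show that every solution $u_\infty$ of Lemma \ref{lem:iter} has infinitely many continuations past $t=0$. We use the following criterion \cite{DS1}, in the form stated in \cite[Theorem 2.4]{DS2}.

\begin{thm}[De Lellis--Sz\'ekelyhidi]\label{thm:DS}
Let $\bar u$, $\bar q$ and the symmetric trace-free matrix $\Sigma^\circ$ be smooth on $\R^n\times(0,\delta)$, and let $\bar e$ be continuous there. Assume that
\[
\partial_t\bar u+\dv\Sigma^\circ+\nabla\bar q=0,\qquad\dv\bar u=0,\qquad\bar u\otimes\bar u-\Sigma^\circ<\tfrac2n\bar e\,\Id,
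\]
and that $\bar u(t)\rightharpoonup\bar u_0$ in $L^2_{\rm loc}$ as $t\downarrow0$. Then \eqref{euler} has infinitely many weak solutions on $[0,\delta)$ with initial value $\bar u_0$ and $\frac12|u|^2=\bar e$ almost everywhere.
\end{thm}

Let $E_0=\|u_\infty(0)\|^2_{L^2}$. For a vector field $\bar u$ and a symmetric matrix field $\Sigma$, put
\[
\mathcal K(\bar u,\Sigma)=\int\Big(\tr\Sigma+n\,\lambda_{\max}(\bar u\otimes\bar u-\Sigma)_+\Big)dx .
\]
Our task is to find a divergence-free $\bar u$ and a stress $\Sigma$ such that
\begin{equation}\label{sub}
\partial_t\bar u+\PP\dv\Sigma=0,\qquad\bar u(0^+)=u_\infty(0),\qquad\mathcal K(\bar u,\Sigma)<E_0\quad\text{for small }t>0 .
\end{equation}
An energy deficit can pay for a small stress. Placed in the $j$-th shear, this stress makes the deficit grow at a rate close to $h_j$, whereas the $L^2$ norm of a disturbance grows at a rate of at most about $h_j/2$. The gap between these rates allows us to hand the deficit from each shear to the preceding one.

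We first compute the response to such a stress, in the notation of \S4. We write $a\odot b=a\otimes b+b\otimes a$. The \emph{strain} of a field is the supremum of the operator norm of its symmetric gradient.

\begin{lem}\label{lem:resp}
Let $u,u_+$ be as in Proposition \ref{prop:step}, with $L$ large, and let $\varrho$ bound the strain of $u$ on $[0,h^{-2/3}]$.

\{i\} On $[0,h_+^{-1/3}]$ the strain of $u_+$ is at most $0.51h_+$. There is a compactly supported matrix field $R\ge0$, smooth in $x$, such that on this interval
\[
\int\tr R\,dx=1,\qquad\int R:\nabla u_+\,dx\le-0.49h_+ .
\]

\{ii\} Let $a(t)\ge0$ be piecewise continuous and supported in $[0,h_+^{-1/3}]$, and let $\bar a(t)=\sup_{[0,t]}a$. Then on $[0,h^{-2/3}]$ there are a divergence-free $Y$ and a symmetric $S$, continuous in time with values in $H^\infty$ and $H^\infty\cap L^1$ respectively, such that $Y(0)=0$ and
\begin{gather}
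\partial_tY+\PP\dv(u_+\odot Y+aR+S)=0,\label{Y}\\
\|Y\|_{L^2}\lesssim\eps^{-1}\bar a\,e^{\varrho t},\qquad\|S\|_{L^1}\lesssim\eps\,\bar a\,e^{\varrho t}.\label{Yb}
\end{gather}
\end{lem}

\begin{proof}
We regard profiles as functions of $(t,x)$ through $x=X(t,\alpha)$ and $\theta=k_*\cdot\alpha/\eps$. Then $\partial_t+u\cdot\nabla$ acts as the time derivative at fixed $(\alpha,\theta)$, and $\nabla\theta=k/\eps$.

On $[0,h_+^{-1/3}]\times\mathcal B$ we have $k=e_1^++o(1)$ and $v=e_2^++o(1)$ as $L\to\infty$. By \eqref{eul},
\[
\nabla u_+=h_+\chi f'\,e_2^+\otimes e_1^++o(h_+),
\]
which gives the bound on the strain. Put
\[
R=c^{-1}\chi(2\alpha)\,g(2h_+^2\theta)\ \omega\otimes\omega,\qquad\omega=(e_1^+-e_2^+)/\sqrt2,
\]
extended periodically in $\theta$, where $c$ normalizes the integral of the trace. The wavelength is much smaller than the radius of $\mathcal B$, so $c\ge h_+^{-C}$. On the support of $R$ we have $\chi f'=1$, and \{i\} follows.

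For \{ii\}, let the profile $Z$ solve
\[
Z'+MZ+aRk=\mu_Zk,\qquad\mu_Z=\frac{2k\cdot MZ+a\,k\cdot Rk}{|k|^2},\qquad Z(0)=0 .
\]
Then $k\cdot Z=0$. By Lemma \ref{lem:ode}\{i\}, $Z$, $Z'$ and their derivatives of order at most two in $(\alpha,\theta)$ are $\cO(\bar a)$. The field
\[
Y^\sharp:=\dv\frac{Z\otimes k-k\otimes Z}{|k|^2}=\eps^{-1}\partial_\theta Z+\cO(\bar a)
\]
is divergence-free. We claim that
\[
G:=\partial_tY^\sharp+u_+\cdot\nabla Y^\sharp+Y^\sharp\cdot\nabla u_++\dv(aR)-\nabla\mu_Z=\cO(\bar a).
\]
With $u$ in place of $u_+$, the terms of order $\eps^{-1}$ add up to $\eps^{-1}\partial_\theta(Z'+MZ+aRk-\mu_Zk)=0$. To estimate the terms containing $u_+-u$, combine \eqref{eul} with
\[
k\cdot v=0,\qquad k\cdot Y^\sharp=\cO(\bar a),\qquad\nabla Y^\sharp=\eps^{-2}\partial_\theta^2Z\otimes k+\cO(\eps^{-1}\bar a).
\]
They are $\cO(\bar a)$ as well, which proves the claim.

The support of $G$ has volume less than one. Let $Y^\flat$ solve the linear problem
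\[
\partial_tY^\flat+\PP\dv(u\odot Y^\flat)=-\PP G,\qquad Y^\flat(0)=0 .
\]
The energy estimate gives $\|Y^\flat\|_{L^2}\lesssim\bar a\,e^{\varrho t}$. We take $Y=Y^\sharp+Y^\flat$ and $S=-(u_+-u)\odot Y^\flat$, and use $\|u_+-u\|_{L^2}\lesssim\eps$.
\end{proof}

Since $u_+$ solves the Euler equations, \eqref{Y} implies
\begin{equation}\label{work}
\frac d{dt}\int u_+\cdot Y\,dx=\int(aR+S):\nabla u_+\,dx .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:wild}]
We use the notation of Lemma \ref{lem:iter}, and recall that $u_{j+1}$ is defined up to time $h_j^{-2/3}$. Only large $j$ are considered, and $o(\cdot)$ refers to $j\to\infty$.

Define times $t_j\downarrow0$ and a continuous increasing function $\sigma$ by
\begin{gather*}
t_j-t_{j+1}=\frac8{h_j}\log\frac{\eps_j}{\eps_{j+1}},\\
\sigma(t)=\eps_{j+1}^6\exp\big(\tfrac34h_j(t-t_{j+1})\big)\quad\text{on }I_j:=[t_{j+1},t_j].
\end{gather*}
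Then $\sigma(t_j)=\eps_j^6$, $\ t_j\le h_j^{-2/3}$, and $h_jt_{j+1}\to0$.

Apply Lemma \ref{lem:resp} to the pair $(u_{j-1},u_j)$, with $a=0.9\,\sigma$ on $I_j$ and $a=0$ elsewhere. By part \{i\} for the preceding pair, we may take $\varrho=0.51h_{j-1}$. Call the resulting fields $R_j,Y_j,S_j$, and note that $Y_j(t_{j+1})=0$. On $I_j$ we have
\[
e^{0.51h_{j-1}t}\le2,\qquad\eps_{j+1}^6\,e^{0.51h_jt}\le2\eps_{j+1}^{1.8}\sigma^{0.7}\le2\sigma .
\]
Therefore \eqref{Yb} gives, on $I_j$,
\begin{equation}\label{small}
\begin{aligned}
\|Y_j\|_{L^2}&\le\eps_j^{-2}\sigma,&\qquad\|S_j\|_{L^1}&\le\eps_j^{1/2}\sigma,\\
\|Y_{j+1}\|_{L^2}&\le\eps_{j+1}^{1/2}\sigma^{1/2},&\qquad\|S_{j+1}\|_{L^1}&\le\eps_{j+1}^{1/2}\sigma .
\end{aligned}
\end{equation}
By Proposition \ref{prop:step}, we also have $\|u_{j+1}-u_j\|_{L^2}\le\eps_{j+1}^{1/2}$ and $\|\nabla u_{j+1}\|_{L^\infty}\le h_{j+1}^2$ on $[0,t_j]$.

On $I_j$ we define
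\begin{align*}
\bar u&=u_{j+1}+Y_{j+1}+Y_j+r_j,\qquad r_j:=\sum_{i>j}(u_{i+1}-u_i+Y_{i+1})(t_i),\\
\Sigma&=u_{j+1}\otimes u_{j+1}+u_{j+1}\odot Y_{j+1}+u_j\odot Y_j+S_{j+1}+S_j+0.9\,\sigma R_j .
\end{align*}
The time independent fields $r_j$ make $\bar u$ continuous in $L^2$ across the times $t_j$, and $\|r_j\|_{L^2}\le3\eps_{j+2}^{1/2}=o(\sigma)$. By \eqref{Y}, $\partial_t\bar u+\PP\dv\Sigma=0$. Moreover $\bar u(t)\to u_\infty(0)$ in $L^2$ as $t\downarrow0$.

Since $\sigma\le\eps_j^6$ on $I_j$, \eqref{small} shows that $\|Y_j\|^2_{L^2}$, $\|Y_{j+1}\|^2_{L^2}$ and $\|u_{j+1}-u_j\|_{L^2}\|Y_j\|_{L^2}$ are all $o(\sigma)$. Conservation of energy for $u_{j+1}$ gives $\|u_{j+1}\|^2_{L^2}=E_0+O(\eps_{j+2}^{1/2})$. Hence
\begin{gather}
\|\Sigma-\bar u\otimes\bar u-0.9\,\sigma R_j\|_{L^1}=o(\sigma),\label{defect}\\
\|\bar u\|_{L^2}^2=E_0+2\int u_j\cdot Y_j\,dx+2\int u_{j+1}\cdot Y_{j+1}\,dx+o(\sigma).\label{energy}
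\end{gather}
By \eqref{work}, Lemma \ref{lem:resp}\{i\} and \eqref{small}, we have on $I_j$
\[
2\frac d{dt}\int u_j\cdot Y_j\,dx\le-0.88\,h_j\sigma\le-\sigma',\qquad\frac d{dt}\int u_{j+1}\cdot Y_{j+1}\,dx=o(\sigma).
\]
Integrate these from $t_{j+1}$, and use the first inequality on $I_{j+1}$ as well. The two integral terms in \eqref{energy} add up to at most $-\sigma(t)+\sigma(t_{j+2})+o(\sigma)$. Thus $\|\bar u\|^2_{L^2}\le E_0-\sigma+o(\sigma)$. Since $R_j\ge0$ and $\int\tr R_j=1$, \eqref{defect} yields
\begin{equation}\label{K}
\mathcal K(\bar u,\Sigma)\le\|\bar u\|_{L^2}^2+0.9\,\sigma+o(\sigma)\le E_0-\sigma/20
\end{equation}
on some interval $(0,\delta)$. This proves \eqref{sub}.

By the appendix, we may assume that $\bar u$, $\Sigma$ and the associated pressure are smooth, and that $\mathcal K(t):=\mathcal K(\bar u(t),\Sigma(t))<E_0$ is continuous. Let $c(t)$ be continuous with $0<c\le E_0-\mathcal K$, and set
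\[
2\bar e=\tr\Sigma+n\,\lambda_{\max}(\bar u\otimes\bar u-\Sigma)_++c(t)\,e^{-\pi|x|^2}.
\]
Theorem \ref{thm:DS} applies, with $\Sigma^\circ$ the trace-free part of $\Sigma$. It gives infinitely many weak solutions issuing from $u_\infty(0)$, with $\|u(t)\|_{L^2}^2=\mathcal K(t)+c(t)$ for almost every $t$. The choice $c=E_0-\mathcal K$ conserves energy, while $c=\frac12(E_0-\mathcal K)$ lowers it. Since $u_\infty$ is continuous in $L^2$ up to $t=0$, each of these solutions continues it as a weak solution. It remains to apply this to the solution constructed in the proof of Theorem \ref{thm:dense}, and to undo the scaling.
\end{proof}

\section{Appendix}

We show how to smooth the pair $(\bar u,\Sigma)$ of \S6 while keeping \eqref{sub}. For $t>0$, the stress $\Sigma$ is piecewise continuous with values in $L^1\cap H^m$ for every $m$. The functional $\mathcal K$ is convex in $\Sigma$, and Lipschitz on bounded subsets of $L^2\times L^1$.

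\medskip
\noindent\{i\} \emph{Smoothing in time.} Let $\{\beta_l\}$ be a locally finite smooth partition of unity on $(0,\delta)$, with compact supports, and pick $s_l\in\operatorname{supp}\beta_l$. Put
\[
\Sigma_1=\sum_l\beta_l\,\Sigma(s_l),\qquad\bar u_1=\bar u-\int_0^t\PP\dv(\Sigma_1-\Sigma).
\]
Given $c_0>0$, we can take the partition so fine that
\[
\|\bar u_1(t)-\bar u(s_l)\|_{L^2}\le c_0\,\sigma(t),\qquad0.9\,\sigma(t)\le\sigma(s_l)\le1.1\,\sigma(t)
\]
whenever $\beta_l(t)\ne0$. For small $c_0$, convexity and \eqref{K} give $\mathcal K(\bar u_1,\Sigma_1)\le E_0-\sigma/30$.

\medskip
\noindent\{ii\} \emph{Smoothing in space.} Fix $t_*\in(0,\delta)$. The difference $\bar u_1(t)-\bar u_1(t_*)$ is smooth, so only the fixed field $\bar u_1(t_*)\in L^2$ needs attention. Write
\[
\bar u_1(t_*)=e^{\Delta}\bar u_1(t_*)+\dv\Xi,\qquad\Xi:=-\int_0^1(\nabla+\nabla^\top)\,e^{s\Delta}\bar u_1(t_*)\,ds\in H^1 .
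\]
Cutting $\Xi$ into compactly supported pieces and mollifying each one, we find smooth symmetric fields $\Xi_l$ with $\|\Xi_l-\Xi\|_{H^1}+\|\Xi_l-\Xi\|_{L^1}$ as small as we please. Set
\[
\bar u_2=\bar u_1+\sum_l\beta_l\,\PP\dv(\Xi_l-\Xi),\qquad\Sigma_2=\Sigma_1-\sum_l\beta_l'\,(\Xi_l-\Xi).
\]
Then $\partial_t\bar u_2+\PP\dv\Sigma_2=0$. Since $\sum\beta_l=1$, the rough field $\Xi$ cancels from both expressions. By interior elliptic regularity, $\bar u_2$, $\Sigma_2$ and the pressure are smooth. For a suitable choice of the $\Xi_l$, the two corrections are bounded by $c_0\sigma(t)$ in $L^2$ and $L^1$, respectively. Hence the initial value is unchanged, and $\mathcal K(\bar u_2,\Sigma_2)$ is continuous in time and at most $E_0-\sigma/40$.

\end{document}
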